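# Every ray in a Hitchin component has a limiting length spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every rank, the rescaled length spectrum of Hitchin representations converges along every ray of the Hitchin base, locally uniformly in the ray. Hence Hitchin's parametrization extends to a continuous surjection from a closed ball onto Parreau's compactification. No condition is imposed on the spectral curve.

## 1. Introduction

Let $X$ be a closed hyperbolic Riemann surface, $\Gamma=\pi_1(X)$, and $B=\bigoplus_{j=2}^nH^0(X,K^j)$. For $q\in B$, let $\rho_q:\Gamma\to SL_n(\mathbb R)$ be the Hitchin representation whose Higgs field has characteristic polynomial $x^n+q_2x^{n-2}+\dots+q_n$. The map $q\mapsto[\rho_q]$ is a homeomorphism onto the Hitchin component [H2]. Put $t\cdot q=(t^jq_j)_j$. For a matrix $g$, let $\lambda(g)\in\mathbb R^n$ list the logarithms of the moduli of its eigenvalues in decreasing order.

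The problem is whether $t^{-1}\lambda(\rho_{t\cdot q}(\gamma))$ converges as $t\to\infty$. This is the existence part, for closed curves, of the Hitchin WKB problem [GMN, KNPS] on the Hitchin section. The best previous results known to me are the following.

- For $n=2$, Wolf [W] proved convergence and recovered Thurston's compactification.
- For $n=3$ and $q=(0,q_3)$, Loftin–Tamburelli–Wolf [LTW] proved convergence with an explicit limit. Reid [R] extended this to sequences of cubic differentials asymptotic to a ray.
- For $n=4$ and $q=(0,0,q_4)$, Ma [Ma] proved convergence with an explicit limit. He leaves open even the rays $(0,\dots,0,q_n)$ for larger $n$.
- In all ranks, Collier–Li [CL], Mochizuki [Mo] and Sagman–Smillie [SS] determined the growth along *noncritical* paths. A homotopy class need not contain such a path.

**Theorem 1.** *For every $n\ge2$, $q\in B$ and $\gamma\in\Gamma$, the limit*
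$$L_q(\gamma)=\lim_{t\to\infty,\ q'\to q}\ t^{-1}\lambda\big(\rho_{t\cdot q'}(\gamma)\big)$$
*exists. It is continuous in $q$, and $L_{t\cdot q}=tL_q$. If $q\neq0$, then $L_q$ is not identically zero.*

Parreau [P] compactifies the Hitchin component by the projective limits of the functions $\lambda\circ\rho$ along divergent sequences. Let $\overline B=B\cup(B\setminus0)/\mathbb R_{>0}$, a closed ball.

**Corollary 2.** *The map $q\mapsto[\rho_q]$ extends, by $[q]\mapsto[L_q]$, to a continuous surjection from $\overline B$ onto Parreau's compactification. Thus every ray converges, and every boundary point is the limit of a ray.*

I do not obtain a closed formula for $L_q$, and I do not claim that the boundary map is injective.

**Method.** Our first step parallels Nie's analysis [N] of a pole of a cubic differential, which builds on Dumas–Wolf [DW]. There one compares the flat connection with a diagonal model on each stable sector. Finitely many matrices connect the models across the unstable directions, and they assemble into a convex polygon.

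We do not compute our analogues of these matrices. We use only that they are finite in number and obey bounds determined by $q$ (§3). If Theorem 1 failed, this would give an algebraic family in which a length varies while the energy is asymptotically constant. Polygons inscribed in the limit curve determine the energy (§§4–5), and their convexity implies that bending does not change it (§6). This contradicts the fact that the energy is a hyperkähler Kähler potential (§7).

## 2. Preliminaries

Let $Y$ be the space of Hermitian metrics of determinant one on $\mathbb C^n$. Let $\kappa(h,h')$ be the decreasing list of logarithms of singular values of the identity $(\mathbb C^n,h)\to(\mathbb C^n,h')$. Put $\delta_j=\kappa_1+\dots+\kappa_j\ge0$ and $d=|\kappa|$. Then $(Y,d)$ is CAT(0), and the functions $\delta_j$ and $h\mapsto\log|v|_h$ are convex. By majorization, $d$ is a nondecreasing function of $(\delta_1,\dots,\delta_{n-1})$.

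For $\rho:\Gamma\to SL_n(\mathbb C)$, let $E(\rho)$ be the infimum of $\int_X|df|^2$ over equivariant Lipschitz maps $f:\tilde X\to Y$. For irreducible $\rho$ it is attained by the harmonic metric, and the flat connection is $\nabla+\Phi+\Phi^*$.

### 2.1 Quoted results

**(F1) Positivity** [La, FG]. A Hitchin representation is absolutely irreducible. For $\gamma\ne1$, the eigenvalues of $\rho(\gamma)$ are real with distinct moduli. There is an equivariant map from $\partial\Gamma$ to full flags. It sends the attracting point $\gamma^+$ to the attracting flag of $\rho(\gamma)$, and cyclically ordered tuples to positive tuples.

The lines of a positive tuple have spanning vectors whose ordered $n\times n$ minors are nonzero and of one sign. Suppose a matrix with positive eigenvalues fixes two flags of a positive tuple. Applying it to all flags on one side of that pair preserves positivity.

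**(F2) Kähler potential** [H1, HKLR]. On the variety of irreducible characters, $E$ is a positive multiple of a Kähler potential for Hitchin's $L^2$ metric. This metric bounds Goldman's form $\Omega(a,b)=\int\operatorname{tr}(a\wedge b)$. So there is $c_0>0$ such that, for every holomorphic two-parameter family of irreducible representations and every $c>0$,
$$c\,\partial_1\bar\partial_1E+c^{-1}\partial_2\bar\partial_2E\ \ge\ c_0|\Omega(\partial_1,\partial_2)|.$$

**(F3) Theta functions.** For $m\ge n+2$, let $A$ be the ring of $SL_n$-invariant polynomials in $v_1,\dots,v_m\in\mathbb C^n$. Let $x_1,\dots,x_N$ be its standard (rectangles) cluster. It consists of $N=\dim A$ Plücker coordinates with pairwise weakly separated index sets. The ring $A$ has a basis of *theta functions* with these properties.

- (a) Each is homogeneous in every $v_i$, and is a Laurent polynomial in $x$ with nonnegative coefficients [GHKK; SW, Theorem 1.3].
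- (b) Give the $x_j$ arbitrary integer weights, and let $\nu(f)$ be the least weight of a monomial in the Laurent expansion of $f$. Then $\nu(\sum c_\theta\theta)=\min_{c_\theta\neq0}\nu(\theta)$.

Property (b) is the valuative independence theorem of Cheung–Magee–Mandel–Muller [CMMM, Theorem 1.1], which I cite in its arXiv version.

**(F4) Kempf–Ness** [KN]. Let a reductive group act linearly on a normed space $W$. Let $P_r$ be homogeneous generators of the invariants, of degrees $d_r$. Then $\inf_g\|gw\|$ and $\max_r|P_r(w)|^{1/d_r}$ agree up to a bounded factor.

We also use three standard CAT(0) inequalities (see [KS, §2]). For geodesics $c,c':[0,1]\to Y$ of lengths $l,l'$,
$$d(c_{1/2},c'_{1/2})^2\le\tfrac12d(c_0,c'_0)^2+\tfrac12d(c_1,c'_1)^2-\tfrac14(l-l')^2,\tag{1}$$
$$d(c_0,c'_1)^2+d(c'_0,c_1)^2\le d(c_0,c'_0)^2+d(c_1,c'_1)^2+2ll'.\tag{2}$$
If $p$ minimizes $V=\sum w_id(\cdot,p_i)^2$, with $w_i>0$, then
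$$V(p')\ge V(p)+\big(\textstyle\sum w_i\big)\,d(p,p')^2.\tag{3}$$

### 2.2 Energy estimates

Let $\eta_1,\dots,\eta_n$ be the local roots of the polynomial of $q$, with multiplicity. Let $S\subset X$ be the finite set where the number of distinct roots drops. A *primitive* is a local map $a$ from $\tilde X\setminus\tilde S$ to $\mathbb R^n_0=\{\sum a_i=0\}$ with $da_i=-2\operatorname{Re}\eta_i$ in some numbering. Put $\mathcal E(q)=\int_X|da|^2$. This function is continuous, is positive for $q\neq0$, and satisfies $\mathcal E(t\cdot q)=t^2\mathcal E(q)$.

For a harmonic metric $f$, Bochner's formula reads
$$\tfrac12\Delta|df|^2=|\nabla df|^2-|df|^2+c\,|[\Phi,\Phi^*]|^2,\qquad c>0.$$
Integration and the mean value inequality give
$$\operatorname{Lip}(f)^2+\int_X|\nabla\Phi|^2+\int_X|[\Phi,\Phi^*]|^2\le CE(\rho).\tag{4}$$
Let $q$ be the characteristic polynomial of $\Phi$. Simpson's inequality $0\le|\Phi|^2-\sum|\eta_i|^2\le C|[\Phi,\Phi^*]|$ (see [SS, §2]) then gives
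$$|E(\rho)-\mathcal E(q)|\le CE(\rho)^{1/2}.\tag{5}$$

Let $T$ be a triangulation of $X$ with edge weights $w_e>0$. Let $E_T(\rho)$ be the infimum of $\sum_{e\in T}w_e\,d(p(e^-),p(e^+))^2$ over equivariant maps $p$ from the vertices of $\tilde T$ to $Y$.

**Lemma 3.** *For each $\varepsilon>0$ there is a weighted triangulation without loop edges such that $(1-\varepsilon)E\le E_T$ for all representations, and $E_T\le(1+\varepsilon)E$ for irreducible ones.*

*Proof.* Replace the metric of $X$ by a piecewise flat one, with bi-Lipschitz constant close to 1. This metric has an acute triangulation [BZ]. Cut each triangle into $M^2$ similar ones. Give each edge half the sum of the cotangents of its two opposite angles.

Given $p$, map each small triangle affinely onto the comparison triangle of the images of its vertices. Then map it to $Y$ by Reshetnyak's 1-Lipschitz majorization. By the cotangent formula, the resulting map has energy at most the discrete energy of $p$.

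Conversely, let $f$ be harmonic. Inside each large triangle the vertices form part of a lattice. Translate those farther than $C/M$ from the sides by a common vector in a fundamental parallelogram, and evaluate $f$ at the resulting points. Average over that vector. By Cauchy–Schwarz and the cotangent formula, the edges between translated vertices contribute on average at most the energy of $f$. The other $O(M)$ edges contribute $O(\operatorname{Lip}(f)^2/M)$ in total. Use (4) and take $M$ large. ∎

In particular, with $g$ running over a finite generating set,
$$E(\rho)\le C\big(1+\max_g\log\|\rho(g)\|\big)^2.\tag{6}$$

### 2.3 Ultralimits

Fix $t_k\to\infty$ and a nonprincipal ultrafilter $\omega$. Limits in $k$ and the phrase "almost all $k$" refer to $\omega$. On the field $\mathbb F=\mathbb C^{\mathbb N}/\omega$ define the *growth*
$$\operatorname{gr}(c)=\lim t_k^{-1}\log|c_k|\in[-\infty,\infty].$$
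Call $c$ *moderate* if $\operatorname{gr}c<\infty$. The set $\mathcal O=\{\operatorname{gr}\le0\}$ is a valuation ring with maximal ideal $\mathfrak m=\{\operatorname{gr}<0\}$.

Let $Y_\omega$ be the ultralimit of $(Y,d/t_k)$, based at the standard metric $p_0$. It is a complete CAT(0) space, and $\kappa$ and $\delta_j$ pass to it. For $p=(h_k)\in Y_\omega$, put $\beta_p(v)=\lim t_k^{-1}\log|v_k|_{h_k}$ on $\mathbb F^n$ and its exterior powers.

A frame $e\in GL_n(\mathbb F)$ *diagonalizes $p$ with exponents $\alpha\in\mathbb R^n$* if
$$\beta_p\big(\textstyle\sum c_ie_i\big)=\max_i(\operatorname{gr}c_i+\alpha_i).$$
In that case $\sum\alpha_i=\operatorname{gr}\det e$. Simultaneous diagonalization of Hermitian forms gives the following facts.

- Any two points $p,p'$ have a common diagonalizing frame. For any such frame, $\kappa(p,p')$ is the decreasing rearrangement of $\alpha'-\alpha$.
- A moderate frame in $SL_n(\mathbb F)$ defines an isometric embedding $\mathbb R^n_0\to Y_\omega$.
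- The pairs $(e,\alpha)$ and $(e',\alpha')$ describe the same point exactly when, for all $i,j$,
$$\operatorname{gr}(e^{-1}e')_{ij}\le\alpha'_j-\alpha_i,\qquad\operatorname{gr}(e'^{-1}e)_{ij}\le\alpha_j-\alpha'_i.\tag{7}$$

Call a sequence of representations $\rho=(\rho_k)$ *tame* if each $\rho(g)$ is moderate, and some $n^2$ of these matrices form a basis of $M_n(\mathbb F)$ whose determinant has finite growth. Then almost all $\rho_k$ are irreducible, and the matrix units are combinations of the $\rho(g)$ with moderate coefficients. So any sequence of metrics that is moved a distance $O(t_k)$ by the generators defines a point of $Y_\omega$. Write $E_\omega(\rho)=\lim t_k^{-2}E(\rho_k)$, which is finite by (6).

## 3. A finite atlas of diagonal models

Fix $q$ and a local coordinate at each point of $\tilde S$. Let $\mathcal U$ be a countable family of bounded simply connected open subsets of $\tilde X\setminus\tilde S$. We require it to contain a base of the topology, and all small sectors with rational radii and angles at points of $\tilde S$.

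Fix a primitive $a^U$ on each $U\in\mathcal U$. We may choose $\mathcal U$ so that these are bounded. When $U\cap gV\ne\emptyset$, put
$$c_{ij}(U,V,g)=\inf_{z\in U\cap gV}\big(a^V_j(g^{-1}z)-a^U_i(z)\big).$$
Let $\Lambda\subset\mathbb R$ be the $\mathbb Q$-span of these numbers. **It is countable, and it is fixed before any sequence of representations is chosen.**

A *$q$-atlas* for a sequence $\rho$ consists of finitely many $U\in\mathcal U$ whose translates cover $\tilde X\setminus\tilde S$, together with frames $e^U\in SL_n(\mathbb F)$ such that
$$\operatorname{gr}\big((e^U)^{-1}\rho(g)e^V\big)_{ij}\le c_{ij}(U,V,g)\quad\text{whenever }U\cap gV\neq\emptyset.\tag{8}$$
These are finitely many inequalities.

**Proposition 4.**

1. *If the $\rho_k$ are irreducible, with characteristic polynomials $t_k\cdot q_k$ where $q_k\to q$, then $\rho$ has a $q$-atlas.*
2. *If a tame sequence has a $q$-atlas with moderate frames, then $E_\omega(\rho)=\mathcal E(q)$.*

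For part 1, conjugate so that the harmonic metrics are standard at a base point. By (4) and (5), they converge to an equivariant Lipschitz map $f:\tilde X\to Y_\omega$.

Consider a segment in $\tilde X\setminus\tilde S$ that is straight in some holomorphic coordinate. Call it *noncritical* if, in some numbering, $\dot a_i>\dot a_{i+1}$ along it unless $\eta_i\equiv\eta_{i+1}$. The next lemma extends the leading-order statement of [Mo, SS] to varying $q_k$.

**Lemma 5.** *For a noncritical segment from $z$ to $z'$, we have $\kappa(f(z),f(z'))=a(z')-a(z)$.*

*Proof.* Put $\hat\Phi_k=\Phi_k/t_k$ and fix a small $\varepsilon>0$. By (4) and Fubini, there are parallel segments within $\varepsilon$ of the given one on which
$$\int|\nabla\hat\Phi_k|^2+t_k^2\,|[\hat\Phi_k,\hat\Phi_k^*]|^2\le C_\varepsilon.$$
In $\nabla$-parallel unitary frames, the $\hat\Phi_k$ are bounded and equicontinuous there. They converge uniformly to a normal matrix with eigenvalues $\eta_i$ along the limit segment. Flat sections therefore solve $\dot x=t_kH_kx$, where $H_k$ converges uniformly to a continuous Hermitian matrix $H$ with eigenvalues $\dot a_i$.

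Gronwall's inequality on $\bigwedge^j\mathbb C^n$ gives $\delta_j\le\int(\dot a_1+\dots+\dot a_j)$.

If $\dot a_j>\dot a_{j+1}$, the top eigenvalue of $H$ on $\bigwedge^j\mathbb C^n$ is simple, and equality holds. To see this, divide the segment into intervals on which $H$ is within $\varepsilon'$ of a constant matrix. For large $k$, a solution that enters an interval within angle $\pi/4$ of the top eigenline leaves it within angle $O(\varepsilon')$. Meanwhile it grows at the top rate, up to $O(\varepsilon')t_k$.

For the other $j$, equality follows because $j\mapsto\delta_j$ is concave, while the upper bound is affine between consecutive gaps. Finally let $\varepsilon\to0$, using that $f$ is Lipschitz. ∎

The next lemma is a standard property of buildings, used in a similar way in [KNPS].

**Lemma 6.** *Suppose $\kappa(p,r)+\kappa(r,p')=\kappa(p,p')$. If $e$ diagonalizes $p$ and $p'$ with exponents $0$ and $\kappa(p,p')$, then it diagonalizes $r$ with exponents $\kappa(p,r)$.*

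*Proof.* Put $b=\kappa(p,r)$. Comparing $r$ with $p$, and then with $p'$, gives
$$\beta_r(e_1\wedge\dots\wedge e_j)\le\sum_{i\le j}b_i,\qquad\beta_r(e_{j+1}\wedge\dots\wedge e_n)\le\sum_{i>j}b_i.$$
The right sides add up to $0=\beta_r(e_1\wedge\dots\wedge e_n)$. So both are equalities, and the product of the sines of the principal angles between the two subspaces has growth 0. Hence all coordinate projections have norm $e^{o(t_k)}$ for the metrics representing $r$. The claim follows. ∎

*Proof of Proposition 4(1).* We find frames that diagonalize $f$ on open sets.

*Regular points.* Through $z_0\notin\tilde S$ draw a short noncritical segment $[z_-,z_+]$. For $z$ near $z_0$, the segments $[z_-,z]$ and $[z,z_+]$ are noncritical with the same numbering. By Lemmas 5 and 6, one frame diagonalizes all these $f(z)$, and its exponents form a primitive.

*Stable directions.* At a point of $\tilde S$, use the coordinate $z$ and normalize $a(0)=0$. For distinct roots, Puiseux expansion gives
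$$d(a_i-a_j)=\operatorname{Re}\big(c_{ij}z^{\nu_{ij}}(1+o(1))\,d\log z\big),\qquad c_{ij}\ne0,\quad\nu_{ij}\ge1.$$
Call an angle $\varphi$ *stable* if every $\operatorname{Re}(c_{ij}e^{\mathrm i\nu_{ij}\varphi})$ is nonzero. The unstable angles form a discrete set. In the $\log z$ plane, consider the half-strip $|z|\le r$, $|\arg z-\varphi|\le\varepsilon$.

Let $\varphi$ be stable and let $r,\varepsilon$ be small. All outward segments of small slope in the half-strip are then noncritical, with one numbering. Put $z_1=re^{\mathrm i\varphi}$. For small $z$ in the half-strip, Lemma 5 and continuity give
$$\kappa(f(0),f(z))=a(z),\qquad\kappa(f(z),f(z_1))=a(z_1)-a(z),\qquad\kappa(f(0),f(z_1))=a(z_1).$$
By Lemma 6, one frame diagonalizes $f$ on a small sector about $\varphi$, with exponents $a_1(z)\ge\dots\ge a_n(z)$.

*Unstable directions.* Choose a nonreal $\chi$ with every $\operatorname{Re}(c_{ij}e^{\mathrm i\nu_{ij}\varphi}\chi)\ne0$. Take $r,\varepsilon$ so small that the segments of direction $\chi$ in the half-strip are noncritical and $\varphi\pm\varepsilon$ are stable. Let $e^\pm$ be the frames found for $\varphi\pm\varepsilon$. Both diagonalize $f(0)$ with exponents 0, so $(e^-)^{-1}e^+\in GL_n(\mathcal O)$.

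Let $\mathcal I\subset GL_n(\mathcal O)$ be the subgroup whose entries above the diagonal lie in $\mathfrak m$. By (7), after right multiplication by an element of $\mathcal I$, the frame $e^\pm$ still diagonalizes $f(z)$ for small $z$ on its ray. By the Bruhat decomposition over $\mathcal O/\mathfrak m$, we may thus assume that $e^+$ and $e^-$ agree up to order. Apply Lemmas 5 and 6 to the segments of direction $\chi$. They show that this frame diagonalizes $f$ on a small sector about $\varphi$.

*Exponents.* Suppose $e$ diagonalizes $f$ on $U$ with exponents $\alpha(z)$. Near a point of $U$, take a frame $e'$ whose exponents form a primitive $a$, and put $g=e^{-1}e'$. Some permutation $\sigma$ satisfies
$$\sum_j\operatorname{gr}g_{\sigma(j)j}\ge\operatorname{gr}\det g=\sum a_j-\sum\alpha_i.$$
By (7), $a_j-\alpha_{\sigma(j)}=\operatorname{gr}g_{\sigma(j)j}$, which is constant. So after reordering and rescaling $e$, we have $\alpha=a^U$ and $\det e=1$.

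Finitely many sectors cover a punctured neighbourhood of each point of $S$, and the rest of $X$ is compact. Equivariance and (7) give (8). ∎

*Proof of Proposition 4(2).* By (7) and (8), the pairs $(\rho(g)e^U,\ a^U\circ g^{-1})$ define an equivariant map $f:\tilde X\setminus\tilde S\to Y_\omega$.

By (5), the characteristic polynomials of the $\rho_k$ are $t_k\cdot q'_k$, with $q'_k$ converging to some $q'$, and $E_\omega(\rho)=\mathcal E(q')$. By tameness and (4), the harmonic metrics converge to a map $f':\tilde X\to Y_\omega$. By the preceding proof, off a finite subset of $X$ the map $f'$ is locally a primitive $a'$ of $q'$ followed by a flat embedding.

Locally, therefore, $d(f,f')^2=Q(a,a')$ with $Q$ convex on $\mathbb R^n_0\times\mathbb R^n_0$. This function is bounded and subharmonic on $X$ minus a finite set, so it is constant.

Subtract from $Q$ a supporting affine function at $(a,a')(z_0)$. Along $(a,a')$ the difference is harmonic, nonnegative and zero at $z_0$, so it vanishes near $z_0$. Thus $Q$ is affine on the segment from $(a,a')(z_0)$ to $(a,a')(z)$. By (1), $|a(z)-a(z_0)|=|a'(z)-a'(z_0)|$. Hence $|da|=|da'|$, and $\mathcal E(q)=\mathcal E(q')$. ∎

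## 4. Planar networks

Let $G$ be a finite connected graph embedded in a disc, with oriented edges. Attach $m\ge n+2$ *legs*, that is, noncrossing arcs from vertices $\operatorname{vx}(1),\dots,\operatorname{vx}(m)$ to the boundary, numbered counterclockwise.

Given $v\in(\mathbb C^n)^m$, a map $h$ from the vertices to $Y$ has *costs* $F_\iota(h)\ge0$. They are $\delta_j(h_{e^-},h_{e^+})$ for each edge $e$ and $1\le j<n$, and $\log^+|v_i|_{h_{\operatorname{vx}(i)}}$ for each leg $i$. For positive integer weights $\mu_\iota$, put
$$N_\mu(v)=\inf_h\sum_\iota\mu_\iota F_\iota(h).$$

**Theorem 7.** *There are finitely many theta functions $\theta_r$, integers $d_r>0$ and a constant $C$ such that, for all $v$,*
$$\Big|N_\mu(v)-\max_r d_r^{-1}\log^+|\theta_r(v)|\Big|\le C.$$

Le and O'Dorney [LO, Le] related particular minimal networks to cluster variables. The idea of using valuative independence to control a limiting potential also appears in Y. Li's work [Li].

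*Proof.* **Step 1: a filtration.** Attach a variable $g_e\in SL_n(\mathbb C)$ to each edge. The gauge group, with one copy of $SL_n(\mathbb C)$ per vertex, acts by $g_e\mapsto k_{e^+}g_ek_{e^-}^{-1}$ and $v_i\mapsto k_{\operatorname{vx}(i)}v_i$. Consider the equivariant map to a linear representation $W$ given by
$$\Psi(g,v)=\bigotimes_{e,j}\big(1\oplus{\textstyle\bigwedge^j}g_e\big)^{\otimes\mu_{e,j}}\otimes\bigotimes_i(1\oplus v_i)^{\otimes\mu_i}.$$
Then $N_\mu(v)=\log\inf_k\|k\Psi(1,v)\|+O(1)$.

Let $\mathcal P_d$ be the space of pullbacks by $\Psi$ of degree $d$ forms on $W$. Put
$$A_d=\{F(1,\cdot):F\in\mathcal P_d\text{ is gauge invariant}\}\subset A.$$
Then $1\in A_1$ and $A_dA_{d'}\subset A_{d+d'}$. Also $\bigcup A_d=A$, since all legs can be transported to one vertex.

By reductivity, $\mathcal R=\bigoplus A_d\tau^d$ is a quotient of the invariant ring of $W$. So it has finitely many generators $f_r\tau^{d_r}$, and we include $\tau$ among them. By (F4),
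$$N_\mu(v)=\log\|v\|_{\mathcal R}+O(1),\qquad\|v\|_{\mathcal R}:=\max_r|f_r(v)|^{1/d_r}\ge1.\tag{9}$$

**Step 2: a Poisson bracket.** For $f\in A$, let $M_i(f)=v_i\otimes\partial f/\partial v_i\in\mathfrak{gl}_n$. Its trace is $D_if$, where $D_i$ is the Euler operator of $v_i$. Put
$$\{f,f'\}=\sum_{i,j}\operatorname{sgn}(i-j)\operatorname{tr}\big(M_i(f)M_j(f')\big).$$
This is the standard bracket on the cone over the Grassmannian, induced by the bivector $\sum_{i<j}E_{ij}\wedge E_{ji}$ of $\mathfrak{gl}_m$.

We claim that *the derivations $x_j^{-1}\{x_j,\cdot\}$ and $D_i$ span all the derivations $x_j\,\partial/\partial x_j$ over $\mathbb C$.* On Plücker coordinates,
$$\{\Delta_I,\Delta_J\}=\sum_{i\in I\setminus J,\ j\in J\setminus I}\operatorname{sgn}(i-j)\,\Delta_{I:i\to j}\,\Delta_{J:j\to i},$$
where the substitutions are made in place. Let $I,J$ be weakly separated. After possibly exchanging them, the sign depends only on $i$. For fixed $i$, the sum of the products over $j$ is $\Delta_I\Delta_J$, by the Plücker relation. Thus $\{x_i,x_j\}\in\mathbb Z\,x_ix_j$.

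Our derivations are therefore integer combinations of the $x_j\,\partial/\partial x_j$. If they did not span, they would all kill some nonconstant Laurent monomial. It would be a torus-invariant rational Casimir function on the Grassmannian. This is impossible, because the standard Poisson structure has only finitely many torus orbits of symplectic leaves, each locally closed [GY]. The claim follows.

**Step 3: $\{A_d,A_{d'}\}\subset A_{d+d'}$.** This step uses planarity, in the manner of Goldman [G] and Fock–Rosly [FR]. Let $f,f'$ come from gauge invariant $F\in\mathcal P_d$ and $F'\in\mathcal P_{d'}$.

For a half-edge or leg $\alpha$ at a vertex, let $J_\alpha\in\mathfrak{sl}_n$ be the derivative of $F$ when $SL_n$ acts at $\alpha$ alone, identified with a matrix by the trace form. Define $J'_\alpha$ likewise from $F'$. These actions are linear on $W$, so the entries of $J_\alpha$ lie in $\mathcal P_d$. For the same reason, $D_iA_d\subset A_d$.

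At a vertex $b$, number the half-edges and legs counterclockwise and put
$$\Pi_b=\sum_{\alpha,\beta}\operatorname{sgn}(\alpha-\beta)\operatorname{tr}(J_\alpha J'_\beta).$$
This is a gauge invariant element of $\mathcal P_{d+d'}$.

Now set all $g_e=1$. The $J_\alpha$ sum to zero at each vertex. They are opposite on the two halves of an edge. On leg $i$ they equal the traceless part $M_i^0(f)$. By planarity, there are matrices $U$ attached to the faces such that $J_\alpha=U_\alpha-U_{\alpha-1}$, the difference of the values to the left and right of $\alpha$. Define $U'$ likewise. Telescoping gives
$$\Pi_b=\sum_{\alpha\text{ at }b}\operatorname{tr}\big(U_\alpha U'_{\alpha-1}-U_{\alpha-1}U'_\alpha\big).$$
In $\sum_b\Pi_b$, the two halves of each edge cancel. By the same identity, the legs contribute $\sum\operatorname{sgn}(i-j)\operatorname{tr}(M_i^0(f)M_j^0(f'))$. Therefore
$$\{f,f'\}=\sum_b\Pi_b+\frac1n\sum_{i,j}\operatorname{sgn}(i-j)\,D_if\,D_jf'\ \in A_{d+d'}.$$
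So $\mathcal R$ is closed under the bracket and under the $D_i$, with $\tau$ treated as a constant.

**Step 4: the valuations at infinity are monomial.** Let $\overline{\mathcal R}$ be the normalization of $\mathcal R$. Let $Z$ be a component of the divisor $\tau=0$ in its spectrum, with order function $\nu$.

Normalization is finite, so there are $u_1,\dots,u_N\in\mathcal R$ that are algebraically independent on $Z$. At a general point of $Z$, these functions and a root $w$ of $\tau$ are local analytic coordinates, with $Z=\{w=0\}$.

The $D_i$ and the bracket kill $w$, and the functions $D_iu_l$ and $\{u_l,u_{l'}\}$ are regular. For a nonzero rational function $f$, the functions $\partial_{u_l}f/f$ are regular at a general point of $Z$. Hence $D_i$ and $f^{-1}\{f,\cdot\}$ are combinations of the $\partial/\partial u_l$ with regular coefficients there. Such derivations do not decrease $\nu$.

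By Step 2, no $x_j\,\partial/\partial x_j$ decreases $\nu$. Each monomial of a Laurent polynomial can be extracted by a polynomial in these operators. So $\nu(f)$ is the least value of $\nu$ on the monomials of $f$, and (F3b) applies to $\nu$.

**Step 5: conclusion.** Let $\theta$ occur in the theta expansion of $f_r$. Along every $Z$ as above,
$$\nu(\theta\tau^{d_r})\ge\nu(f_r\tau^{d_r})\ge0.$$
Also $\theta\tau^{d_r}\in A[\tau^{\pm1}]=\mathcal R[\tau^{-1}]$, so it has no other poles. Thus $\theta\tau^{d_r}$ is integral over $\mathcal R$.

Evaluate an equation of integral dependence at $v$ and $\tau=\|v\|_{\mathcal R}^{-1}$. There all the generators have modulus at most 1, so $|\theta(v)|\le C\|v\|_{\mathcal R}^{d_r}$. Conversely, $f_r$ is a linear combination of these $\theta$. Now apply (9). ∎

## 5. Inscribed polygons determine the energy

Fix $\gamma\neq1$. A *polygon* is a tuple $\mathbf g=(g_1,\dots,g_m)$ in $\Gamma$, with $m\ge n+2$, such that the points $g_i\gamma^+$ are distinct and in counterclockwise order. Write $\rho(\mathbf g)v=(\rho(g_i)v)_i$.

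**Proposition 8.** *Let $\rho,\rho'$ be tame sequences, and let $v,v'\in\mathbb F^n$ be moderate. Suppose that*
$$\operatorname{gr}\theta(\rho(\mathbf g)v)=\operatorname{gr}\theta(\rho'(\mathbf g)v')\in\mathbb R$$
*for every polygon $\mathbf g$ and every theta function or Plücker coordinate $\theta$. Then $E_\omega(\rho)=E_\omega(\rho')$.*

*Proof.* Fix $T$ as in Lemma 3. By tameness, almost minimizers for $E_T(\rho_k)$ and $E_T(\rho'_k)$ converge to equivariant minimizers $f,f'$ with values in $Y_\omega$. They are *harmonic*: each vertex goes to the weighted barycentre of the images of its neighbours. By Lemma 3, it suffices to show that their edge lengths $l_e$ and $l'_e$ agree.

*A planar network.* Take a circle of large radius $R$ about a point $o\in\tilde X$, avoiding the vertices. Keep the vertices and edges of $\tilde T$ that lie inside it. Cut the circle into arcs $J$ of length between 1 and 2, and put a new vertex $b_J$ just outside each arc.

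Join consecutive $b_J$. Whenever an edge from an interior vertex first meets the circle in $J$, redirect it from there to $b_J$. Call all these new edges *rim edges*. Call an interior vertex *deep* if it meets no rim edge.

Choose $g_J\in\Gamma$ with $g_Jo$ at bounded distance from $J$. The shadow of $J$ from $o$ has visual size bounded below when seen from $g_Jo$, and $\Gamma\gamma^+$ is dense. So there is a finite set $\Sigma\subset\Gamma$, independent of $R$ and $J$, such that the interior of this shadow contains $n$ distinct points $g_Js_i\gamma^+$ with $s_i\in\Sigma$.

Attach $n$ legs to $b_J$, in order, carrying the vectors $\rho(g_Js_i)v$. All the legs together form a polygon. Use the same graph for $\rho'$, with the vectors $\rho'(g_Js_i)v'$. Below, constants do not depend on $R$.

*The legs pin the rim.* The determinant of the vectors $\rho(s_i)v$ has finite growth. By Cramer's rule, if their $\beta_p$-values are at most $C$, then $d(p,p_0)\le C'$. So a bound on the leg costs at $b_J$ keeps its image at bounded distance from $\rho(g_J)p_0$. The same holds for $\rho'$.

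*The two networks have the same achievable costs.* Let $\mathcal D$ be the set of vectors that dominate, coordinate by coordinate, the cost vector of some map from the vertices to $Y_\omega$. Define $\mathcal D'$ likewise for $\rho'$.

Both sets are convex. By pinning, the maps with given cost bounds form a bounded closed convex set. Nested nonempty sets of this kind have a common point in a complete CAT(0) space, so $\mathcal D$ and $\mathcal D'$ are closed.

Pinning also shows that almost minimizers for $N_\mu$ stay within $O(t_k)$ of the base point. Hence
$$\inf_{\mathcal D}\langle\mu,\cdot\rangle=\lim t_k^{-1}N_\mu(\rho_k(\mathbf g)v_k).$$
By Theorem 7 and the hypothesis, this number is the same for $\mathcal D'$. A closed, convex, upward closed subset of the nonnegative orthant is determined by these infima for positive integer $\mu$. So $\mathcal D=\mathcal D'$.

*Comparison maps.* Extend $f$ by $b_J\mapsto\rho(g_J)p_0$, and extend $f'$ likewise. Their rim and leg costs are at most a constant $C_1$. Among maps whose rim and leg costs for $\rho$ are at most $C_1$, let $p$ minimize the discrete energy of the kept edges.

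Since $\mathcal D=\mathcal D'$, there is a map $p'$ for $\rho'$ none of whose costs exceeds the corresponding cost of $p$. By symmetry the two minima are equal. So $p'$ is also a minimizer, and $p,p'$ have the same lengths $\bar l_e$ on the kept edges. Both maps are harmonic at the deep vertices.

At a deep vertex $b$, apply (3) to both $f$ and $p$, and apply (2) to each edge $e=bb'$. This gives
$$\sum_{e=bb'}w_e\big(d(f(b'),p(b'))^2-d(f(b),p(b))^2\big)\ge\sum_{e\ni b}w_e(l_e-\bar l_e)^2.$$
The same holds for $f'$ and $p'$. Let $\mathcal M$ be the weighted averaging operator on $\tilde T$, and put $U=d(f,p)^2+d(f',p')^2$. At deep vertices,
$$\mathcal MU-U\ge\psi,\qquad\psi(b):=\frac{\sum_{e\ni b}w_e(l_e-l'_e)^2}{2\sum_{e\ni b}w_e}\ge0.$$
At the other interior vertices, pinning gives $U\le C_2$. By the maximum principle, $0\le U\le C_2$ at all interior vertices.

Iterate from a fixed vertex $b_0$ and let $R\to\infty$. This gives $\sum_{j\ge0}\mathcal M^j\psi(b_0)\le C_2$. But $\psi$ is $\Gamma$-invariant, and the random walk on the finite graph $T$ is recurrent. So $\psi=0$. ∎

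## 6. Bending

Let $\gamma$ be represented by a simple closed geodesic. Choose $o\in\tilde X$ in a complementary region of its lifts that is adjacent to the axis of $\gamma$.

Let $\rho$ be a representation, and let $P$ be a rank one projector commuting with $\rho(\gamma)$. For a lift $l=g\cdot\mathrm{axis}(\gamma)$ and $u\in\mathbb C^*$, put
$$P_l=\rho(g)P\rho(g)^{-1},\qquad c_l=u^{-1}\big(1+(u^n-1)P_l\big)\in SL_n(\mathbb C).$$
The bent representation is
$$\rho^u(g)=c_{l_1}^{\epsilon_1}\cdots c_{l_r}^{\epsilon_r}\rho(g),$$
where $[o,go]$ crosses $l_1,\dots,l_r$ in that order, with signs $\epsilon_i$. Note that $\rho^1=\rho$ and $\rho^u(\gamma)=\rho(\gamma)$.

**Lemma 9.** *Let $\rho$ be Hitchin, and let $v$ be a real eigenvector for the top eigenvalue of $\rho(\gamma)$. If $g_1\gamma^+,\dots,g_n\gamma^+$ are distinct, then $\det(\rho^u(g_i)v)$ is a nonzero Laurent polynomial in $u$ whose coefficients have one sign.*

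*Proof.* Give each lift $l$ that separates $o$ from some $g_io$ its own variable $s_l$, and replace $c_l^{\pm1}$ by $1+(s_l-1)P_l$. Call the resulting determinant $D(s)$. Up to a power of $u$, our determinant is obtained by setting $s_l=u^{\pm n}$.

All columns that involve $s_l$ have the same factors to the left of it. So $s_l$ enters through a matrix of rank at most one, and $D$ is affine in each variable.

Let all $s_l$ be positive. Start with the positive tuple of flags at the $g_i\gamma^+$ and at the endpoints of these lifts. Apply $1+(s_l-1)P_l$ to the flags beyond $l$, treating the farthest lifts first. The lifts are disjoint, so by (F1) the tuple stays positive. The columns span the lines of $n$ of its flags. Hence $D(s)\ne0$.

Each monomial of a multi-affine polynomial dominates the others somewhere in the positive orthant. So all coefficients of $D$ have one sign. ∎

## 7. Proof of Theorem 1

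Let $\gamma\ne1$. By Scott's theorem [S], $\gamma$ is represented by a simple closed geodesic in a finite cover of $X$. Hitchin's construction commutes with pullback, so we may assume that $\gamma$ is simple.

By (4) and (5), the function $t^{-1}\lambda_i(\rho_{t\cdot q'}(\gamma))$ is bounded as $(t,q')\to(\infty,q)$. Suppose that it does not converge for some $i$. It is continuous, so its limit values fill a nontrivial interval. Choose a limit value $L\notin\Lambda$, attained along a sequence $(t_k,q_k)$. By Proposition 4, the sequence $\rho_{t_k\cdot q_k}$ has a $q$-atlas.

### Step 1: an algebraic family

There is a sequence $H_k\to\infty$ of growth 0 such that each entry in (8) is bounded in modulus by $H_ke^{t_kc}$, where $c$ is the corresponding constant. Let $b$ be the finite tuple consisting of $H$ and these sequences $e^{t_kc}$. Let $\mathbb F_0\subset\mathbb F$ be the algebraic closure of $\mathbb C(b)$.

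*Every nonzero element of $\mathbb F_0$ has growth in $\Lambda$.* Indeed, an element of $\mathbb C[b]$ is a sum $\sum_{c\in\Lambda}p_c(H)e^{t_kc}$ with polynomial coefficients $p_c$. Its growth is the largest $c$ with $p_c\ne0$. A nonzero algebraic element has finite growth, and two terms of its equation must have equal growth.

Consider real tuples $(b,y,z)$, with $z=(\rho,P,v,(e^U))$, subject to the following conditions.

- The representation $\rho$ is Hitchin.
- The $i$-th eigenvalue of $\rho(\gamma)$ has modulus $y$ and spectral projector $P$.
- The vector $v\neq0$ is a top eigenvector of $\rho(\gamma)$.
- The frames $e^U\in SL_n(\mathbb C)$, recorded by their real and imaginary parts, satisfy the bounds given by $b$.

The Hitchin representations form a union of components of a real algebraic set, so these tuples form a semialgebraic set. Choose a semialgebraic section $z=\sigma(b,y)$ over its projection [BCR].

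Fix our $b$, and work over the real closed field of real elements of $\mathbb F_0$. The domain of $\sigma(b,\cdot)$ is a finite union of intervals and points. Off a finite set the section is continuous, and each coordinate satisfies a polynomial equation over $\mathbb F_0[y]$ with nonzero discriminant.

Call *exceptional* the points of that finite set, the endpoints, and the complex zeros of the leading coefficients and discriminants. They all lie in $\mathbb F_0$. So there is a bounded open interval $I\ni L$ whose closure contains none of their growths.

The original sequence gives a point of the domain with growth $L$. By Łoś's theorem, for almost all $k$ the map $\zeta\mapsto\sigma(b_k,e^\zeta)$ is therefore defined on $t_kI$. It extends holomorphically to the strip $\operatorname{Re}\zeta\in t_kI$, with an imaginary period independent of $k$.

Write $\rho_k(\zeta),P_k(\zeta),v_k(\zeta)$ for the components. Polynomial identities persist under continuation. So $\rho_k(\zeta)$ is a representation, and $P_k(\zeta)$ is a rank one projector commuting with $\rho_k(\zeta)(\gamma)$, which acts on its image by $\pm e^\zeta$.

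**Claim.** *Let $f$ be a polynomial in the coordinates of $z$, and let $s\in I\setminus\Lambda$. Either $f_k(\zeta)\equiv0$ for almost all $k$, or $\operatorname{gr}f_k(\zeta_k)$ is finite and is the same for all sequences with $\operatorname{Re}\zeta_k=st_k$.*

Suppose the first alternative fails. Then $f$ satisfies an equation $\sum_jQ_j(e^\zeta)f^j=0$, with $Q_j\in\mathbb F_0[y]$ and $Q_0\neq0$. Since $s\notin\Lambda$, the monomials of each $Q_j(e^{\zeta_k})$ have distinct growths. So the growth of $Q_j(e^{\zeta_k})$ depends only on $s$.

Two terms of the equation must have equal growth, so $\operatorname{gr}f_k(\zeta_k)$ lies in a fixed finite subset of $\mathbb R$. If it took two values, the intermediate value theorem would produce all values between them. This proves the Claim.

For $s\in I\setminus\Lambda$, the sequence $\rho_k(st_k)$ is Hitchin. By absolute irreducibility, words of bounded length span $M_n$. The Claim then shows that the sequence is tame and that its frames are moderate. These frames form a $q$-atlas. By Proposition 4,
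$$E_\omega\big(\rho_k(st_k)\big)=\mathcal E(q).\tag{10}$$

### Step 2: the averaged energy is constant on a segment

Let $\rho_k(\zeta,\zeta')$ be the bending of $\rho_k(\zeta)$ by $P_k(\zeta)$ and $u=e^{\zeta'}$. Define
$$G_k(s,r)=t_k^{-2}\cdot\big(\text{mean of }E(\rho_k(\zeta,\zeta'))\text{ over }\operatorname{Re}\zeta=st_k,\ \operatorname{Re}\zeta'=rt_k\big).$$
By periodicity this is a mean over a compact torus. We show that
$$\lim G_k(s,0)=\mathcal E(q)\qquad\text{for }s\in I\setminus\Lambda.\tag{11}$$

For a Laurent polynomial in $u$ with moderate coefficients, let $\operatorname{Gr}$ be the largest growth of a coefficient. By Gauss's lemma it is additive on products.

Let $\mathbf g$ be a polygon, and let $\theta$ be a theta function or Plücker coordinate. Then $\theta(\rho^u(\mathbf g)v)$ is a Laurent polynomial in $u$ whose coefficients are polynomials in $z$. By the Claim, its $\operatorname{Gr}$ is the same for all sequences with $\operatorname{Re}\zeta_k=st_k$.

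We compute it at the real points $\zeta_k=st_k$. Change the signs of the vectors, and of one coordinate if necessary, so that all Plücker coordinates are positive at $u=1$. This does not affect $|\theta|$. By Lemma 9, the Plücker coordinates then have nonnegative coefficients in $u$. By (F3a), so does $x^M\theta$, for a suitable monomial $x^M$. For both $x^M$ and $x^M\theta$, the value of $\operatorname{Gr}$ is therefore the growth at $u=1$. Subtracting gives
$$\operatorname{Gr}\theta(\rho^u(\mathbf g)v)=\operatorname{gr}\theta\big(\rho_k(st_k)(\mathbf g)\,v_k(st_k)\big).\tag{12}$$
The values on the right are nonzero by positivity, so this growth is finite by the Claim.

By the Claim and (6), the integrands defining $G_k(s,0)$ are uniformly bounded. Suppose (11) fails. Then for some $\varepsilon>0$ and almost all $k$, the set where $|t_k^{-2}E-\mathcal E(q)|>\varepsilon$ has measure greater than $\varepsilon$ in the torus.

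List the countably many Laurent polynomials above. Add the determinant of the $n^2$ matrices $\rho^u(g)$, for the elements $g$ that witness the tameness of $\rho_k(st_k)$. Consider a Laurent polynomial of bounded degree. The set of $|u|=1$ where its modulus is less than $t_k^{-1}$ times its largest coefficient has measure tending to 0, uniformly in the polynomial.

By a diagonal choice, we find points $(\zeta_k,\zeta'_k)$ in the bad sets at which every listed polynomial has growth equal to its $\operatorname{Gr}$. The sequence $\rho_k(\zeta_k,\zeta'_k)$ is then tame, because $\operatorname{Gr}$ is at least the growth at $u=1$.

By (12), Proposition 8 applies to this sequence and to $\rho_k(st_k)$, with the vectors $v_k(\zeta_k)$ and $v_k(st_k)$. By (10), the limiting energy is $\mathcal E(q)$. This contradicts the choice of the points, and proves (11).

### Step 3: it cannot be constant

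The derivative $\partial_{\zeta'}$ is Goldman's twist along $\gamma$ by $nP-1$. His duality formula [G] gives
$$\Omega(\partial_\zeta,\partial_{\zeta'})=\pm\operatorname{tr}\big((nP-1)\,\rho(\gamma)^{-1}\partial_\zeta\rho(\gamma)\big)=\pm n.$$
The last equality holds because $\rho(\gamma)$ has determinant 1 and acts by $\pm e^\zeta$ on the image of $P$.

The reducible parameters form a proper analytic subset. Off that subset, $E$ is plurisubharmonic and satisfies (F2). It is locally bounded by (6), so it extends plurisubharmonically across the subset. The extension satisfies (F2) as a distribution. The subset has measure zero in each torus.

Averaging shows that $G_k$ is convex and that, for every $c>0$,
$$c\,\partial_s^2G_k+c^{-1}\partial_r^2G_k\ge4nc_0\tag{13}$$
as distributions.

The $G_k$ are nonnegative. By the Claim and (6), they are bounded along $\omega$ at every point with $s\notin\Lambda$. So they converge locally uniformly to a finite convex function $G$ on $I\times\mathbb R$, which also satisfies (13). By (11), $G=\mathcal E(q)$ on $I\times\{0\}$.

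We finish with a version of the Alexandrov–Heinz strict convexity argument. A subgradient of $G$ at a point of $I\times\{0\}$ has the form $(0,p)$, so it is a subgradient at every point of that segment. Thus the right derivative $p=\partial_r^+G(s,0)$ does not depend on $s$. By Dini's theorem,
$$G_0:=G-\mathcal E(q)-pr=o(r)\quad\text{as }r\downarrow0,$$
locally uniformly in $s$.

Take a smooth $\chi\ge0$, not identically zero, with compact support in $I\times(0,1)$. Test (13) against $\chi(s,r/\delta)$ with $c=1/\delta$. This gives
$$4nc_0\,\delta\iint\chi\ \le\ \delta^{-1}\iint G_0(s,r)\,(\Delta\chi)(s,r/\delta)\,ds\,dr\ =\ o(\delta),$$
a contradiction. So the limit $L_q(\gamma)$ exists.

### Step 4: the remaining assertions

Continuity follows from the existence of the joint limit in $(t,q')$. Homogeneity is immediate.

Suppose $L_q\equiv0$. Then every trace of $\rho_{t\cdot q}$ is at most $e^{o(t)}$ in modulus. Finitely many traces of words generate the conjugation invariants of a tuple of matrices. By (F4), the generators of $\Gamma$ can therefore be conjugated to have images of norm $e^{o(t)}$. By (6), $E(\rho_{t\cdot q})=o(t^2)$. By (5), $\mathcal E(q)=0$, so $q=0$. This proves Theorem 1. ∎

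*Proof of Corollary 2.* By Theorem 1, the extension is well defined and continuous. Its image is compact and contains the Hitchin component, which is dense. So the extension is onto. ∎
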